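\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Per}{Per}

\title[Brakke solutions of volume preserving mean curvature flow]{Existence of Brakke solutions for volume preserving mean curvature flow via phase field method}
\author{Claude}
\date{Autonomous unpublished manuscript}
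\keywords{volume preserving mean curvature flow, Allen--Cahn equation, Brakke flow}
\subjclass[2020]{Primary 35K93, Secondary 53E10}

\begin{document}
\begin{abstract}
We study the singular limits of the nonlocal Allen--Cahn equations of Rubinstein--Sternberg and of Golovaty, in every dimension and without assuming convergence of the energy. Each limit is a family of integral varifolds, and the phase boundary obeys the law of volume preserving mean curvature flow with no multiplicity factor. Brakke's inequality holds with no error term outside a discrete set of times. For initial data with bounded density ratios we construct a global solution which satisfies it at all times.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$ and $\Omega=(\R/\mathbb Z)^d$. The smooth boundaries $M_t$ of sets $U_t\subset\Omega$ move by volume preserving mean curvature flow when their normal velocity is
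\begin{equation}\label{mcf}
v=h-\langle h\cdot\nu\rangle\nu .
\end{equation}
Here $h$ is the mean curvature vector, $\nu$ is the inner unit normal, and $\langle\cdot\rangle$ is the average over $M_t$. The measures $\mu_t=\HH^{d-1}\lfloor M_t$ then satisfy, with equality,
\begin{equation}\label{brakke}
\mu_t(\zeta(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega\zeta_t+(\nabla\zeta-\zeta h)\cdot v\,d\mu_tdt
\qquad(0\le\zeta\in C^1).
\end{equation}
Following Brakke \cite{Br}, one uses this inequality to define the motion past singularities.

Global smooth solutions of \eqref{mcf} exist for convex data \cite{Ga,Hu} and near spheres \cite{ES}. For general data, Mugnai, Seis and Spadaro \cite{MSS} constructed flat flows. These solve \eqref{mcf} in the sense of distributions if the approximating perimeters converge.

We now turn to phase field models. Put $W(s)=(1-s^2)^2/2$ and $k(s)=s-s^3/3$. Rubinstein and Sternberg \cite{RS} introduced the equation
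\begin{equation}\label{rs}
\ep\varphi_t=\ep\Delta\varphi-\frac{W'(\varphi)}\ep+\lambda_1^\ep(t),
\end{equation}
where $\lambda_1^\ep$ keeps $\int_\Omega\varphi\,dx$ constant. Golovaty \cite{Go} considered
\begin{equation}\label{go}
\ep\varphi_t=\ep\Delta\varphi-\frac{W'(\varphi)}\ep+\lambda_0^\ep(t)\sqrt{2W(\varphi)},
\end{equation}
where $\lambda_0^\ep$ keeps $\int_\Omega k(\varphi)\,dx$ constant. Both approximate smooth flows \cite{CHL,KL}. Past singularities, Laux and Simon \cite{LS} treated \eqref{rs} under the assumption of energy convergence. Takasao \cite{Ta17} proved without this assumption that, for $d=2,3$, solutions of \eqref{go} converge to an $L^2$-flow. Its velocity on the phase boundary is
\begin{equation}\label{old}
v=h-\frac{\lambda}{\theta}\nu,
\end{equation}
where $\theta$ is the multiplicity and $\lambda$ is the weak limit of the multipliers. In \cite{Ta23} he obtained \eqref{old} in all dimensions from a penalized version of \eqref{go}. Both papers leave the unconditional convergence of \eqref{rs} open. Poiatti \cite{Po} constructed varifold solutions with the weak-strong uniqueness property. Chiesa and Takasao \cite{CT} proved a version of \eqref{brakke} for the flow of \cite{Ta23}, with an error term $CR^{d-1}(1+t_2-t_1)\|\zeta\|_\infty$ for $\zeta$ supported in a ball of radius $R$. As they explain, the obstruction to \eqref{brakke} itself is that the multipliers converge only weakly in $L^2$.

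We improve the main theorem of \cite{Ta17}, and the results of \cite{Ta23,CT}, in three ways (Theorems \ref{main1} and \ref{main2}).
\begin{enumerate}
\item Both \eqref{rs} and \eqref{go} converge unconditionally, in all dimensions and for initial sets which merely have finite perimeter.
\item The factor $1/\theta$ disappears from \eqref{old}, and $\lambda=\langle h\cdot\nu\rangle$. Thus \eqref{mcf} itself holds on the phase boundary.
\item Under the density bound on the initial data assumed in those papers, every limit satisfies \eqref{brakke} away from finitely many times, and there is a global solution which satisfies it at all times.
\end{enumerate}

The first point rests on an exact change of unknown that turns \eqref{rs} into a small perturbation of \eqref{go}. For the other two we do not try to prove strong convergence of the multipliers. We show instead that the mass of an integral flow cannot grow gradually in excess of \eqref{brakke}. It can only grow by a jump of the multiplicity, and each such jump costs a definite amount of energy.

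Several tools are taken from earlier work. The estimate for the multiplier follows Bronsard and Stoth \cite{BS}. The gradient bound, the monotonicity formula and the clearing-out argument follow Ilmanen \cite{Il} and \cite{Ta17}. Integrality for the unforced equation is due to Tonegawa \cite{To}; our proof uses Allard's constancy lemma \cite{Al86}, an approach also taken for stationary phase fields by De Rosa and Pigati \cite{DP}. The blow-up argument is in the spirit of \cite[Chapter 5]{Br} and \cite{Me} (see \cite{LW} for rectifiability of unforced Brakke flows). It uses the weighted monotonicity formula \cite{Ec} and distance barriers as in \cite{BSS}. A stationary counterpart of (2) is due to R\"oger and Tonegawa \cite{RT}.

Section 2 contains the notation and the theorems. In Section 3 we reduce the two equations to one and derive the basic estimates. The limit is shown to be an integral $L^2$-flow in Section 4. Section 5 gives a second order flatness estimate, from which the theorems are deduced in Section 6.

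\section{Preliminaries and main results}
Throughout, $m=d-1$ and $\sigma=\int_{-1}^1\sqrt{2W}=4/3$. Functions and measures on $\Omega$ are extended periodically to $\R^d$. We write $x=(x',y)\in\R^m\times\R$, denote balls of $\R^m$ by $B_R'$, and put $Q_R(x,t)=B_R(x)\times(t-R^2,t+R^2)$. A set $U$ of finite perimeter $\Per(U)$ has reduced boundary $\partial^*U$ and inner normal $\nu$.

We refer to \cite{Si} for varifolds. A measure $\theta\HH^m\lfloor M$ with $M$ countably rectifiable is \emph{integral} if $\theta$ is integer valued. We write $n$ for a unit normal and $P=I-n\otimes n$. The generalized mean curvature $h$ of such a measure is defined by the condition that $P:\nabla X+h\cdot X$ has integral zero for every $X\in C_c^1$. We use the following theorems.
\begin{itemize}
\item A varifold with locally bounded first variation and a.e.\ positive upper $m$-density is rectifiable. A limit of integral varifolds with locally uniformly bounded mass and first variation is integral \cite[5.5, 6.4]{Al72}.
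\item The generalized mean curvature of an integral varifold is a.e.\ normal \cite[5.8]{Br}.
\item A Radon measure whose $m$-density exists in $(0,\infty)$ a.e.\ is rectifiable \cite{Pr}.
\item Besicovitch's covering theorem holds for the cylinders $Q_R$ \cite{It}. Hence so do the differentiation theorems for Radon measures.
\end{itemize}

\begin{definition}[\cite{MR}]
Let $d\mu=d\mu_tdt$. The family $\{\mu_t\}_{t\ge0}$ is an \emph{$L^2$-flow} with velocity $v$ if $\mu_t$ is integral and has a generalized mean curvature $h$ for a.e.\ $t$, if $h,v\in L^2_{loc}(\mu)$ with $v$ normal $\mu$-a.e., and if for every $T$
\[
\Big|\int\zeta_t+\nabla\zeta\cdot v\,d\mu\Big|\le C_T\|\zeta\|_\infty\qquad\text{for all }\zeta\in C_c^1(\Omega\times(0,T)).
\]
\end{definition}

Let $U_0\subset\Omega$ have finite perimeter, with $0<\LL^d(U_0)<1$. Set
\[
e_\ep(\varphi)=\frac{\ep|\nabla\varphi|^2}2+\frac{W(\varphi)}\ep .
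\]
Along a sequence $\ep\to0$ we take initial data $\varphi^\ep_0=\tanh(r_0^\ep/\ep)$, with $r_0^\ep\in C^\infty(\Omega)$, such that
\begin{equation}\label{data}
|\nabla r_0^\ep|\le1,\qquad\varphi_0^\ep\to2\chi_{U_0}-1\ \text{ in }L^1,\qquad\frac1\sigma\int_\Omega e_\ep(\varphi_0^\ep)\,dx\to\Per(U_0).
\end{equation}
Such data always exist: one approximates $U_0$ by smooth sets, truncates their signed distance functions, and takes a diagonal sequence (cf.\ \cite[Section 2.2]{Ta23}). Both equations have global solutions with these data, and $|\varphi^\ep|<1$ for \eqref{go} (see \cite{RS,Go,Ta17}). Some statements use the density bound
\begin{equation}\label{dens0}
\sup_{x\in\Omega,\ R\le1}R^{-m}\,\HH^m(\partial^*U_0\cap B_R(x))\le D_0 .
\end{equation}

\begin{theorem}\label{main1}
Let $d\ge2$, and let $\varphi^\ep$ be the solutions of \eqref{rs}, or of \eqref{go}, with data \eqref{data}. Along a subsequence there are Radon measures $\{\mu_t\}_{t\ge0}$ and sets $\{U_t\}_{t\ge0}$ with the following properties, where $\chi(\cdot,t)=\chi_{U_t}$ and $\lambda(t)=\langle h\cdot\nu\rangle$ is the average over $\partial^*U_t$.
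\begin{enumerate}
\item[(a)] $\sigma^{-1}e_\ep(\varphi^\ep)\,dx\to\mu_t$ for a.e.\ $t$, and $\varphi^\ep\to2\chi-1$ in $L^1(\Omega)$ for every $t$. The functions $\frac32\lambda_1^\ep$, respectively $\lambda_0^\ep$, converge to $\lambda$ weakly in $L^2_{loc}([0,\infty))$.
\item[(b)] $\mu_t$ is left continuous in $t$, and $\mu_0=\|\nabla\chi_{U_0}\|$. For every $t$, $\mu_t$ is integral, $\|\nabla\chi_{U_t}\|\le\mu_t$ and $\LL^d(U_t)=\LL^d(U_0)$. Also $\chi\in BV_{loc}\cap C^{1/2}_{loc}([0,\infty);L^1(\Omega))$.
\item[(c)] (Motion law) $\{\mu_t\}$ is an $L^2$-flow with velocity
\[
v=h-\langle h\cdot\nu\rangle\nu\quad\text{on }\partial^*U_t,\qquad v=h\quad\text{elsewhere},
\]
and $\chi_t+v\cdot\nabla\chi=0$ as measures. For a.e.\ $t$ with $\lambda(t)\ne0$, the multiplicity of $\mu_t$ is $1$ a.e.\ on $\partial^*U_t$.
\item[(d)] $\mu_{t_2}(\Omega)+\int_{t_1}^{t_2}\int_\Omega|v|^2d\mu_tdt\le\mu_{t_1}(\Omega)$ for all $0\le t_1<t_2$.
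\item[(e)] (Brakke's inequality) There is a set $\EE\subset(0,\infty)$ such that \eqref{brakke} holds whenever $[t_1,t_2)\cap\EE=\emptyset$. The set $\EE\cap[\tau,\infty)$ is finite for each $\tau>0$. If \eqref{dens0} holds, $\EE$ is finite.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
Let $d\ge2$, let $U_0$ satisfy \eqref{dens0}, and let $\delta>0$. There are $\{\mu_t\}_{t\ge0}$ and $\{U_t\}_{t\ge0}$ which satisfy (b), (c) and (d), and which satisfy \eqref{brakke} for all $0\le t_1<t_2<\infty$. Moreover $\mu_t(\Omega)\le\Per(U_t)+\delta$ for all but finitely many $t$.
\end{theorem}

\begin{remark}
We do not prove that one can take $\delta=0$, which would give a distributional solution with no hidden boundary. We also do not know whether $\EE$ can be nonempty; the solution in Theorem \ref{main2} is obtained by restarting the flow finitely many times. The model of Brassel and Bretin \cite{BB} is not covered.
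\end{remark}

We will use twice the following form of Allard's constancy lemma \cite{Al86}. Fix $0\le\zeta_0\in C_c^\infty(B'_{1/4})$ with $\int\zeta_0=1$.

\begin{lemma}\label{const}
Let $F\in L^1(B'_{1/2})$ satisfy $\nabla F=\dv B+b$, where $B$ and $b$ are measures of total mass at most $\delta$. Then
\[
\LL^m\big(B'_{1/4}\cap\{|F-\textstyle\int F\zeta_0|>s\}\big)\le C\delta/s\qquad\text{for all }s>0.
\]
\end{lemma}
\begin{proof}
By mollification we may assume that the data are smooth. Take a cut-off $\eta$ equal to $1$ on $B'_{3/8}$, and let $F_1$ be the Newtonian potential with $\Delta F_1=\dv\dv(\eta B)+\dv(\eta b)$. By the Calder\'on--Zygmund theorem, $F_1$ is bounded by $C\delta$ in weak $L^1(B'_{1/2})$. By duality, $|\int F_1\psi|\le C\delta\|\psi\|_{C^1}$ for $\psi\in C_c^\infty(B'_{1/2})$. The function $F-F_1$ is harmonic in $B'_{3/8}$, and its gradient tested with $\psi$ is at most $C\delta\|\psi\|_{C^2}$. The mean value property gives $|\nabla(F-F_1)|\le C\delta$ on $B'_{1/4}$. Hence $|F-\int F\zeta_0|\le|F_1|+C\delta$ there.
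\end{proof}

\section{Energy estimates}
Put $w_\ep(\varphi)=-\ep\Delta\varphi+W'(\varphi)/\ep$ and $\TT_\ep(\varphi)=e_\ep(\varphi)I-\ep\nabla\varphi\otimes\nabla\varphi$, so that $\dv\TT_\ep=w_\ep\nabla\varphi$. With $F_0=k$ and $F_1(s)=s$, both equations read $\ep\varphi_t=-w_\ep+\lambda_i^\ep F_i'(\varphi)$, and $\int F_i(\varphi)\,dx$ is conserved. Therefore
\begin{equation}\label{diss}
\frac d{dt}\int_\Omega e_\ep(\varphi^\ep)\,dx=-\int_\Omega\ep(\varphi_t^\ep)^2dx .
\end{equation}
The constants $C_1,C_2$ below depend only on $d$, $\LL^d(U_0)$ and an upper bound for $\Per(U_0)$.

\begin{proposition}\label{mult}
For small $\ep$ and all $t$, $|\lambda_i^\ep(t)|^2\le C_1\big(1+\int_\Omega\ep(\varphi_t^\ep)^2dx\big)$.
\end{proposition}
\begin{proof}
Testing the equation with $X\cdot\nabla\varphi$ gives
\[
\lambda_i^\ep\int F_i(\varphi)\dv X\,dx=\int\TT_\ep:\nabla X-\ep\varphi_t\,X\cdot\nabla\varphi\,dx .
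\]
It suffices to find $X$ with $\|X\|_{C^1}\le1$ for which the integral on the left is bounded below. By Modica--Mortola compactness, any sequence $\varphi^\ep(\cdot,t_\ep)$ with $\ep\to0$ subconverges in $L^1$ to some $2\chi_U-1$ with $\LL^d(U)=\LL^d(U_0)$ and $\Per(U)\le\Per(U_0)$. These sets form a compact family in $L^1$. On this family $\sup_{\|X\|_{C^1}\le1}\int_U\dv X$ is continuous and positive, so it has a positive minimum.
\end{proof}

For \eqref{rs} the quantity $\iint w_\ep(\varphi^\ep)^2/\ep$ is not known to be bounded; this is the difficulty pointed out in \cite{Ta17,Ta23}. We avoid it by normalizing $\varphi^\ep$ with two spatially constant solutions.

\begin{proposition}\label{reduce}
For small $\ep$ there are $u^\ep$ with $|u^\ep|<1$ and $u^\ep(\cdot,0)=\varphi_0^\ep$, and continuous functions $\lambda^\ep(t)$ and $\beta^\ep(t)\le0$, such that
\begin{equation}\label{ac}
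\ep u^\ep_t=-w_\ep(u^\ep)+f^\ep,\qquad f^\ep=(\lambda^\ep+\beta^\ep u^\ep)(1-(u^\ep)^2).
\end{equation}
As $\ep\to0$, $u^\ep-\varphi^\ep\to0$ uniformly, $e_\ep(u^\ep)-e_\ep(\varphi^\ep)\to0$ in $L^1_{loc}$, and $\beta^\ep\to0$ in $L^2_{loc}$. For every $\delta>0$,
\begin{equation}\label{lamcomp}
\limsup_{\ep\to0}\int_{t_1}^{t_2}|\lambda^\ep|^2dt\le C\limsup_{\ep\to0}\int_{(t_1-\delta)^+}^{t_2}|\lambda_i^\ep|^2dt .
\end{equation}
Finally, $\lambda^\ep=\lambda_0^\ep$ for \eqref{go}, and $\lambda^\ep-\frac32\lambda_1^\ep\rightharpoonup0$ for \eqref{rs}.
\end{proposition}
\begin{proof}
For \eqref{go} take $u^\ep=\varphi^\ep$ and $\beta^\ep=0$. Consider \eqref{rs}. Since $\ep\lambda_1^\ep=\int_\Omega W'(\varphi^\ep)\,dx$ and $|W'|\le C(\sqrt W+W)$, we have $|\ep\lambda_1^\ep|\le C\sqrt\ep$. Let $m_\pm(t)$ solve
\[
\ep^2m_\pm'=-W'(m_\pm)+\ep\lambda_1^\ep,\qquad m_\pm(0)=\pm1 .
\]
Then $|m_\pm\mp1|\le C\sqrt\ep$ because $W''(\pm1)>0$, and $m_-<\varphi^\ep<m_+$ by comparison. Write $m_\pm=c\pm b$. Then
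\begin{equation}\label{bc}
\ep^2b'=2b(1-b^2-3c^2),\qquad\ep^2c'=-2c(c^2+3b^2-1)+\ep\lambda_1^\ep .
\end{equation}
Set $u^\ep=(\varphi^\ep-c)/b$. Expanding $W'(c+bu)$ and using \eqref{bc}, we find
\[
\ep^2(u_t-\Delta u)=(1-u^2)(2b^2u+6bc).
\]
This is \eqref{ac} with $\lambda^\ep=6bc/\ep$ and $\beta^\ep=-2(1-b^2)/\ep$.

By \eqref{bc}, $\ep^2(1-b^2)'=-4b^2(1-b^2)+12b^2c^2$. Let $E(t)=\ep^{-2}e^{-3t/\ep^2}$ for $t>0$. As $c$ and $b-1$ are $O(\sqrt\ep)$, Duhamel's formula gives
\[
|c|\le\ep\,E*|\lambda_1^\ep|,\qquad0\le1-b^2\le C\,E*c^2\le C\sqrt\ep\,E*|c| .
\]
By \eqref{diss} and Proposition \ref{mult}, $\lambda_1^\ep$ is bounded in $L^2_{loc}$. Hence \eqref{lamcomp} holds, and $\beta^\ep=O(\sqrt\ep)$ and $|c|+1-b=O(\ep)$ in $L^2_{loc}$. It follows that $\sqrt\ep\,\nabla(\varphi^\ep-u^\ep)$ and $\ep^{-1/2}(\sqrt{W(\varphi^\ep)}-\sqrt{W(u^\ep)})$ tend to $0$ in $L^2_{loc}$. This gives the claim on the energies. Finally $\lambda_1^\ep=\ep c'+(4+o(1))c/\ep$, and $\ep c'\to0$ in distributions.
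\end{proof}

From now on $e$, $w$, $\TT$ refer to $u=u^\ep$. We put
\[
d\mu_t^\ep=\sigma^{-1}e\,dx,\qquad\xi=\frac{\ep|\nabla u|^2}2-\frac{W(u)}\ep,\qquad a=|\lambda^\ep|+|\beta^\ep|.
\]
For $\zeta\in C^1$, \eqref{ac} gives
\begin{gather}
\frac d{dt}\int\zeta e\,dx=\int\zeta_te-\ep u_t\nabla u\cdot\nabla\zeta+\zeta wu_t\,dx,\label{loc}\\
wu_t=-\frac{(w-f/2)^2}\ep+\frac{f^2}{4\ep},\qquad\frac{f^2}{4\ep}\le\frac{a^2}2e.\label{square}
\end{gather}
By Gronwall's inequality,
\begin{equation}\label{bounds}
\sup_{t\le T}\mu_t^\ep(\Omega)+\int_0^T\!\!\int_\Omega\frac{w^2}\ep+\ep u_t^2\,dxdt\le C(T).
\end{equation}
Let $\rho_{y,s}(x,t)=(4\pi(s-t))^{-m/2}\exp\big(-\frac{|x-y|^2}{4(s-t)}\big)$ for $t<s$, and define $r=r^\ep$ by $u=\tanh(r/\ep)$.

\begin{proposition}\label{mono}
We have $|\nabla r|\le1$, that is, $\xi\le0$. For $\rho=\rho_{y,s}$,
\[
\frac d{dt}\int_{\R^d}\rho\,d\mu_t^\ep\le\frac{a^2}2\int_{\R^d}\rho\,d\mu_t^\ep .
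\]
\end{proposition}
\begin{proof}
Equation \eqref{ac} is equivalent to
\begin{equation}\label{req}
r_t=\Delta r+\frac{2u}\ep(1-|\nabla r|^2)+\lambda^\ep+\beta^\ep u .
\end{equation}
Since $\beta^\ep\le0$, the function $q=|\nabla r|^2$ satisfies
\[
q_t\le\Delta q-\frac{4u}\ep\nabla r\cdot\nabla q+\frac{4(1-u^2)}{\ep^2}q(1-q).
\]
Thus $q\le1$ by the maximum principle.

With $A=\ep\nabla\rho\cdot\nabla u/\rho$ we have $(f-w)(w-A)\le f^2/4-Aw+A^2$. So \eqref{loc} and $\dv\TT=w\nabla u$ give
\[
\frac d{dt}\int\rho e\,dx\le\int\rho_te+\TT:\nabla^2\rho+\frac{\ep(\nabla\rho\cdot\nabla u)^2}\rho+\frac{\rho f^2}{4\ep}\,dx
=\int\frac{\rho\,\xi}{2(s-t)}+\frac{\rho f^2}{4\ep}\,dx .
\]
We conclude by \eqref{square}.
\end{proof}

We now pass to a subsequence. We may assume that $\lambda^\ep\rightharpoonup\lambda$ in $L^2_{loc}$; this $\lambda$ is identified with $\langle h\cdot\nu\rangle$ in Section 6. We may also assume that, as measures,
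\[
\sigma^{-1}wu_t\,dxdt\to S,\qquad\tfrac12a^2dt\to\Lambda_0,
\]
and that $|wu_t|\,dxdt$ converges. Let $J$ be the countable set consisting of $0$ and the times charged by $\Lambda_0$ or by this last limit. By \eqref{loc}, \eqref{bounds} and Helly's theorem, there is a left continuous family $\mu_t$, with $\mu_0=\lim\mu_0^\ep$, such that
\begin{equation}\label{contconv}
\mu^\ep_{t_\ep}\to\mu_t\qquad\text{whenever }t_\ep\to t\notin J .
\end{equation}
The right limit is denoted by $\mu_{t+}$, and $d\mu=d\mu_tdt$.

We have $|\nabla k(u)|\le e$ and $|\partial_tk(u)|\le(2e\,\ep u_t^2)^{1/2}$. Hence we may assume that $k(u)/\sigma+\frac12\to\chi(\cdot,t)=\chi_{U_t}$ in $L^1(\Omega)$ for every $t$, with $\chi\in BV_{loc}\cap C_{loc}^{1/2}([0,\infty);L^1)$. The conservation law gives $\LL^d(U_t)=\LL^d(U_0)$. By lower semicontinuity, $\|\nabla\chi_{U_t}\|\le\mu_t$ and $\|\nabla\chi_{U_t}\|\le\mu_{t+}$ for all $t$.

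By Proposition \ref{reduce} we may assume that $\sigma^{-1}e_\ep(\varphi^\ep)dx\to\mu_t$ for a.e.\ $t$. So $\mu_t(\Omega)$ is nonincreasing by \eqref{diss}, and \eqref{data} yields $\mu_{0+}=\mu_0=\|\nabla\chi_{U_0}\|$. Proposition \ref{mult}, \eqref{diss} and \eqref{lamcomp} give
\begin{equation}\label{Lam}
\tfrac12\int_{t_1}^{t_2}\lambda^2dt\le\Lambda_0([t_1,t_2))\le C_2\big(t_2-t_1+\mu_{t_1}(\Omega)-\mu_{t_2}(\Omega)\big).
\end{equation}
Thus, by Proposition \ref{mono}, $G_{y,s}(t)=\int\rho_{y,s}\,d\mu_t$ satisfies
\begin{equation}\label{gauss}
G_{y,s}(t_2)\le e^{C_2(t_2-t_1+\mu_{t_1}(\Omega)-\mu_{t_2}(\Omega))}G_{y,s}(t_1)\qquad(0\le t_1<t_2<s).
\end{equation}
In particular the Gaussian density $\Theta(y,s)=\lim_{t\uparrow s}G_{y,s}(t)$ exists. Since $\mu_t(B_R(y))\le CR^mG_{y,t+R^2}(t)$, using \eqref{gauss} with $t_1=(t-1)^+$ gives
\begin{equation}\label{dens}
\mu_t(B_R(y))\le D(t)R^m\qquad(R\le1).
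\end{equation}
Here $D(t)=C\min(t,1)^{-m/2}$ in general, and $D(t)=C$ under \eqref{dens0}. The constant $C$ depends only on $d$, $C_2$, the perimeter bound and, in the second case, $D_0$.

Let $Z\subset\Omega\times(0,\infty)$ be the closed set of accumulation points of the sets $\{|u^\ep|\le\frac12\}$ as $\ep\to0$, and let $Z_t$ be its time slices.

\begin{proposition}\label{clear}
For $(y,s)\in Z$ and $t<s\le T$ we have $G_{y,s}(t)\ge c(T)>0$. For $t>0$, $\spt\mu_t\subset Z_t$ and $\HH^m(Z_t)<\infty$. In particular the upper $m$-density of $\mu_t$ is positive $\mu_t$-a.e.
\end{proposition}
\begin{proof}
If $|u(y_\ep,s_\ep)|\le\frac12$, then $|r(\cdot,s_\ep)|\le2\ep$ on $B_\ep(y_\ep)$. So $\int\rho_{y_\ep,s_\ep+\ep^2}\,d\mu^\ep_{s_\ep}\ge c$, and Proposition \ref{mono} gives the first claim.

Together with \eqref{dens}, this claim gives $\mu_{t-\tau}(B_{L\sqrt\tau}(y))\ge c'\tau^{m/2}$ for $y\in Z_t$, small $\tau$ and a large fixed $L$. A maximal disjoint family of such balls has at most $C\tau^{-m/2}$ members, and the doubled balls cover $Z_t$. Hence $\HH^m(Z_t)<\infty$.

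Near a point outside $Z$ we have $\pm u>\frac12$, and so $W'(u)(u\mp1)\ge W(u)$. Multiply $w$ by $\zeta^2(u\mp1)$, for a cut-off $\zeta$, and use \eqref{bounds}. This gives $\iint\zeta^2e\le C\sqrt\ep$. So $\mu$ vanishes off $Z$, and $\spt\mu_t\subset Z_t$ by left continuity. The last assertion follows from \cite[Theorem 3.2]{Si}.
\end{proof}

\section{Existence of $L^2$-flow}
\begin{proposition}\label{static}
Let $t\notin J$, and suppose that $\int_\Omega w^2/\ep\,dx$ is bounded at time $t$ along a subsequence. Then $\mu_t$ is integral. Along this subsequence $\xi\to0$ in $L^1(\Omega)$ and $\sigma^{-1}\TT\,dx\to P\mu_t$.
\end{proposition}
\begin{proof}
\emph{Step 1: rectifiability.} Along a further subsequence,
\[
\sigma^{-1}\TT\,dx\to\bar\TT,\qquad\sigma^{-1}|\xi|\,dx\to\bar\xi\le\mu_t,\qquad\sigma^{-1}w\nabla u\,dx\to\bar h\mu_t,
\]
where $\bar h\in L^2(\mu_t)$. We have $\bar\TT\le\mu_tI$, $\tr\bar\TT=m\mu_t+\bar\xi$ and $\dv\bar\TT=\bar h\mu_t$. Test the last identity with radial fields centered at $x$. For $M(R)=\mu_t(B_R(x))$ this gives, in distributions,
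\[
RM'(R)\ge mM(R)+\bar\xi(B_R(x))-R\int_{B_R(x)}|\bar h|\,d\mu_t .
\]
At $\mu_t$-a.e.\ $x$ with $d\bar\xi/d\mu_t>0$, the right side is at least $(m+\delta)M(R)$ for some $\delta>0$ and all small $R$. Then $M(R)=O(R^{m+\delta})$. By Proposition \ref{clear} such points are $\mu_t$-negligible, so $\bar\xi=0$.

Let $n_\ep=\nabla u/|\nabla u|$, chosen arbitrarily where $\nabla u=0$. Then $\TT=e(I-n_\ep\otimes n_\ep)-\xi\,n_\ep\otimes n_\ep$. Hence any limit of the varifolds with weight $\mu^\ep_t$ and normal $n_\ep$ has bounded first variation. It is rectifiable by Allard's theorem, and therefore determined by $\mu_t$.

\emph{Step 2: reduction to a line.} Take a point at which $\mu_t$ has a tangent plane, say $\{y=0\}$, with multiplicity $\theta$, and at which a weak limit of $w^2/\ep$ has finite derivative with respect to $\mu_t$. Almost every point is of this kind. By rescaling and a diagonal argument we get functions $u$, with parameters $\ep\to0$, such that locally
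\[
\sigma^{-1}e\,dx\to\theta\HH^m\lfloor\{y=0\},\qquad\int|\xi|+\ep|\nabla'u|^2+\frac{w^2}\ep\,dx\to0 .
\]
Here $\nabla'$ is the gradient in $x'$. Since $\ep^3|\Delta u|^2\le2\ep w^2+Ce$, the interior $L^2$ estimate shows that $\ep^3|\nabla^2u|^2$ is locally bounded in $L^1$.

Let $\eta\in C_c^\infty(-2,2)$ be a cut-off equal to $1$ on $[-1,1]$, and put $F(x')=\sigma^{-1}\int\eta(y)e\,dy$. Test $\dv\TT=w\nabla u$ with horizontal fields $\eta(y)Y(x')$. We find $\nabla'F=\dv B+b$ with $B,b\to0$ in $L^1(B'_{1/2})$. By Lemma \ref{const}, $F\to\theta$ in measure on $B'_{1/4}$. So we can choose vertical lines on which $F\to\theta$ and
\[
\int_{-2}^2|\xi|+\ep|\nabla'u|^2dy+\int_{1\le|y|\le2}e\,dy\to0,\qquad\int_{-2}^2\ep^3u_{yy}^2+e\,dy\le C .
\]

\emph{Step 3: quantization.} On such a line let $p=r_y\in[-1,1]$. We have $\ep u_y^2/2=Wp^2/\ep$ and $u_{yy}=(1-u^2)(p_y/\ep-2up^2/\ep^2)$. Therefore
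\[
\int_{-2}^2\frac W\ep(1-p^2)\,dy\to0,\qquad\int_{-2}^2\ep Wp_y^2\,dy\le C .
\]
By the Cauchy--Schwarz inequality, $\int_{\{|p|<1/2\}}W|p_y|\,dy\to0$. By the coarea formula there are regular values $c\in(-\frac12,\frac12)$ of $p$ with $\sum_{\{p=c\}}W(u)\to0$. Choose also points $y_-\in(-2,-1)$ and $y_+\in(1,2)$ at which $W(u)\to0$.

Let $s=\operatorname{sign}(p-c)$. Since $k(u)_y=2Wp/\ep$ and $|p|\le|\nabla r|\le1$, we have $|e-s\,k(u)_y|\le C(1-p^2)W/\ep$. Thus
\[
\sigma F=\int_{y_-}^{y_+}s\,k(u)_y\,dy+o(1).
\]
The points $\{p=c\}$ cut $[y_-,y_+]$ into intervals on which $s$ is constant. At each endpoint, $k(u)$ is within $2W(u)$ of $\pm\sigma/2$. So the integral is within $o(1)$ of $\sigma\mathbb Z$, and $\theta$ is an integer.
\end{proof}

By \eqref{bounds} we may assume that, in space-time,
\[
\sigma^{-1}w\nabla u\to h\mu,\qquad-\sigma^{-1}\ep u_t\nabla u\to v\mu,\qquad-\sigma^{-1}f\nabla u\to g\mu,
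\]
with $h,v,g\in L^2_{loc}(\mu)$. By \eqref{ac}, $v=h+g$. The limit of \eqref{loc} is
\begin{equation}\label{transport}
\mu_t(\zeta)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\zeta_t+v\cdot\nabla\zeta\,d\mu_tdt+\int_{\Omega\times[t_1,t_2)}\zeta\,dS .
\end{equation}

\begin{proposition}\label{flow}
$\{\mu_t\}$ is an $L^2$-flow with mean curvature $h$ and velocity $v$. We have $g=-\lambda\nu/\theta$ on $\partial^*U_t$, where $\theta$ is the multiplicity, and $g=0$ elsewhere. Moreover $\chi_t+v\cdot\nabla\chi=0$, and $\int_{\partial^*U_t}v\cdot\nu\,d\HH^m=0$ for a.e.\ $t$.
\end{proposition}
\begin{proof}
By Fatou's lemma and Proposition \ref{static}, $\mu_t$ is integral for a.e.\ $t$. Fix $X\in C_c^1$ and $N>0$. The difference $\sigma^{-1}\int\TT:\nabla X\,dx-\int P:\nabla X\,d\mu_t$ is bounded. Multiplied by the indicator of $\{t:\int w^2/\ep\le N\}$, it tends to $0$ for a.e.\ $t$. The remaining times in $[0,T]$ have measure at most $C/N$. So the difference tends to $0$ in $L^1_{loc}$, and $h(\cdot,t)$ is the mean curvature of $\mu_t$ for a.e.\ $t$.

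We have $f\nabla u=\lambda^\ep\nabla k(u)+o(1)$ in $L^1_{loc}$, and $k(u)$ converges strongly in $L^2_{loc}$. Hence $g\mu=-\lambda\nabla\chi$, which is the stated formula. Both $h$ and $g$ are normal, so \eqref{transport} shows that we have an $L^2$-flow.

For the equation of $\chi$ we argue as in \cite{MR}. The bounds for the derivatives of $k(u)$ show that the space-time gradient $D\chi$ is absolutely continuous with respect to $\mu$. So at $|D\chi|$-a.e.\ point $p$, the Euclidean blow-up of $\mu$ is a multiple of $\HH^d$ on the tangent plane of $\partial^*\{\chi=1\}$. We may assume that $p$ is a Lebesgue point of $v$ and that $d|S|/d\mu$ is finite at $p$. The blow-up of \eqref{transport} then says that this measure is invariant in the direction $(v(p),1)$. Thus $(v,1)\cdot D\chi=0$. The last claim follows since $\LL^d(U_t)$ is constant.
\end{proof}

Define the \emph{defect measure}
\[
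\DD=S+(h\cdot v)\mu .
\]
By \eqref{transport}, inequality \eqref{brakke} holds if $\DD\le0$ on $\Omega\times[t_1,t_2)$. The restriction of $\DD$ to $\Omega\times\{t\}$ is $\mu_{t+}-\mu_t$. Let $\Lambda$ be obtained from $\Lambda_0$ by replacing each atom of mass $\alpha$ by one of mass $e^\alpha-1$.

\begin{proposition}\label{defect}
We have $\mu_{t+}\le e^{\Lambda_0(\{t\})}\mu_t$ and
\begin{equation}\label{Dbound}
d\DD\le d\mu_t\,d\Lambda(t)-\tfrac14|g|^2d\mu .
\end{equation}
If $q=(y,s)$, $t_1<s$, and $\phi\ge0$ is smooth with compact support in $\R^d\times[t_1,s]$, then
\begin{multline}\label{weighted}
\phi(q)\Theta(q)\le e^{\Lambda([t_1,s))}\Big(\int\phi\rho_q\,d\mu_{t_1}\\
+\int_{t_1}^s\!\!\int\rho_q\,(\phi_t-P:\nabla^2\phi+g\cdot\nabla\phi)^+d\mu_tdt\Big).
\end{multline}
\end{proposition}
\begin{proof}
Apply Gronwall's inequality to \eqref{loc} and \eqref{square} on $[t-\delta,t+\delta]$. The term containing $\nabla\zeta$ contributes $O(\sqrt\delta)$, so we obtain the first claim. It also gives \eqref{Dbound} on $\Omega\times J$.

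Off $\Omega\times J$, the limit of $\frac12a^2d\mu_t^\ep dt$ is $d\mu_td\Lambda_0$, by \eqref{contconv}. Since $\ep|\nabla u|^2\le e$, any limit of $(w-f/2)^2/(\sigma\ep)$ is at least $|h+g/2|^2\mu$. Now \eqref{Dbound} follows from \eqref{square} and $h\cdot v-|h+g/2|^2=-|g|^2/4$.

Use \eqref{transport} and \eqref{Dbound} with $\zeta=\phi\rho$, and add the first variation identity for the field $\phi\nabla\rho-\rho\nabla\phi$. Let $b=(n\cdot\nabla\rho)n/\rho$, so that $\rho_t+P:\nabla^2\rho=-\rho|b|^2$. For $F(t)=\mu_t(\phi\rho)$ we get
\[
dF\le F\,d\Lambda+\Big(\int\rho(\phi_t-P:\nabla^2\phi+g\cdot\nabla\phi)-\phi\rho\,|h-b+g/2|^2d\mu_t\Big)dt .
\]
Since $F(t)\to\phi(q)\Theta(q)$ as $t\uparrow s$, Gronwall's inequality gives \eqref{weighted}.
\end{proof}

For a point $(x_0,t_0)$ and $R>0$, define the rescaled measures
\[
\mu_t^R(A)=R^{-m}\mu_{t_0+R^2t}(x_0+RA).
\]

\begin{proposition}\label{alltimes}
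For every $t_0>0$ the measures $\mu_{t_0}$ and $\mu_{t_0+}$ are integral, and the multiplicity of $\mu_{t_0}$ is $\Theta(\cdot,t_0)$ a.e. If $t_0\notin J$, then at $\mu_{t_0}$-a.e.\ $x_0$ the measures $\mu_t^R$ converge, locally uniformly in $t\in\R$, to the tangent measure of $\mu_{t_0}$.
\end{proposition}
\begin{proof}
Let $\mathfrak m=|S|+(|h|^2+|v|^2)\mu$. The total mass of $\mathfrak m$ on $\{0<|t-t_0|<\delta\}$ tends to $0$ with $\delta$. The usual density estimate, applied to its projection to $\Omega$, gives
\[
\mathfrak m\big(Q_R(x_0,t_0)\setminus\{t=t_0\}\big)=o(R^m)\qquad\text{for }\HH^m\text{-a.e.\ }x_0 .
\]
By \eqref{dens}, this holds for $\mu_{t_0}$-a.e.\ $x_0$. At such a point, \eqref{transport} gives $\mu_t^R-\mu_0^R\to0$ for $t<0$ and $\mu_t^R-\mu_{0+}^R\to0$ for $t>0$, locally uniformly in $t$. Also, the mean curvature of the rescaled flow tends to $0$ in $L^2_{loc}$.

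The Gaussian tails are controlled by \eqref{dens}. So every limit $\bar\mu$ of $\mu_0^R$ satisfies
\[
(4\pi s)^{-m/2}\int e^{-|x|^2/4s}d\bar\mu=\Theta(x_0,t_0)\qquad\text{for all }s>0.
\]
By uniqueness of the Laplace transform, $\bar\mu(B_L)=\Theta(x_0,t_0)\LL^m(B'_L)$ for all $L$. Thus the density of $\mu_{t_0}$ at $x_0$ exists and equals $\Theta(x_0,t_0)$, which is positive by Proposition \ref{clear}. By Preiss' theorem $\mu_{t_0}$ is rectifiable, and so is $\mu_{t_0+}\le C\mu_{t_0}$.

At a.e.\ point, the tangent measures of $\mu_{t_0}$ and $\mu_{t_0+}$ are limits of integral measures $\mu^R_{t_R}$ with $t_R<0$, respectively $t_R>0$. We can choose these times so that the mean curvature tends to $0$ in $L^2_{loc}$. By Allard's compactness theorem the multiplicities are integers.
\end{proof}

\section{Flatness at regular points}
Let $d\Lambda'=dt+d\Lambda$ and $d\gamma=d\mu_t\,d\Lambda'(t)$. For $p=(x_0,t_0)$ with $t_0\notin J$, put
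\[
\kappa(R)=\Lambda'((t_0-R^2,t_0+R^2)).
\]
Then $2R^2\le\kappa(R)\to0$ as $R\to0$, and $\gamma(Q_R(p))\le CR^m\kappa(R)$ by \eqref{dens}. Let $\delta_p$ be the derivative of $\DD$ with respect to $\gamma$ at $p$.

\begin{definition}
The point $p$ is \emph{regular} if the following hold as $R\to0$.
\begin{enumerate}
\item[(R1)] $\mu_t^R\to\theta\HH^m\lfloor\Pi$ locally uniformly in $t$, for a hyperplane $\Pi$ and an integer $\theta\ge1$. The set $\{\Theta(\cdot,t_0)=\theta\}$ has $\mu_{t_0}$-density one at $x_0$.
\item[(R2)] $|\DD-\delta_p\gamma|(Q_R(p))=o(R^m\kappa(R))$.
\item[(R3)] $\int_{Q_R(p)}|h-h_0|^2+|v-v_0|^2d\mu=o(R^m\kappa(R))$, where either
\begin{enumerate}
\item[(i)] $\kappa(R)=O(R^2)$, and $h_0=h(p)$ and $v_0=v(p)$ are normal to $\Pi$; or
\item[(ii)] $\kappa(R)/R^2\to\infty$ and $h_0=v_0=0$.
\end{enumerate}
\end{enumerate}
\end{definition}

For $\Lambda'$-a.e.\ $t_0\notin J$, $\mu_{t_0}$-a.e.\ $x_0$ gives a regular point. Indeed, (R1) follows from Proposition \ref{alltimes}, and (R2) and (R3) from the differentiation theorem. Case (i) occurs on the absolutely continuous part of $\Lambda'$. Case (ii) occurs on the singular part, where $\gamma$ is singular with respect to $\mu$.

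Fix a regular point $p$; constants may now depend on $p$. \emph{At scale $R$} we rescale all objects parabolically about $p$ and keep their names. Thus $h_0,v_0,\lambda$ are multiplied by $R$, and $\Lambda,\Lambda'$ are pushed forward in time. With $\kappa=\kappa(R)$ we have
\begin{equation}\label{scaled}
\begin{gathered}
|h_0|+|v_0|\le C\sqrt\kappa,\qquad\int_{Q_1}|h-h_0|^2+|v-v_0|^2d\mu=o(\kappa),\\
|S|(Q_1)+\Lambda((-1,1))+\int_{-1}^1\lambda^2dt\le C\kappa .
\end{gathered}
\end{equation}
The set $Z\cap Q_1$ lies within $o(1)$ of $\Pi\times\R$. Indeed, if $(y,s)$ is a limit of points of these sets, then (R1) and Proposition \ref{clear} give $\theta\exp(-\operatorname{dist}(y,\Pi)^2/4\tau)\ge c$ for all $\tau>0$.

Let $\mathcal P_R$ be the class of polynomials, at scale $R$, of the form
\[
\ell(x,t)=\mathbf e\cdot(x-tv_0)-\tfrac12x\cdot Ax-y_0,
\]
where $|\mathbf e|=1$, $y_0\in\R$, and $A=A(\ell)$ is symmetric with $A\mathbf e=0$ and $\tr A=h_0\cdot\mathbf e$. Put $H(\ell)=\sup_{Z\cap Q_1}|\ell|$.

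If $R$, $H(\ell)$ and $A$ tend to $0$, then $\mathbf e^\perp\to\Pi$. We always rotate the coordinates so that $\mathbf e$ is the $y$-direction. Test functions of $x'$ are tacitly multiplied by a cut-off in $y$ which equals $1$ near $Z\cap Q_1$. Fix a cut-off $\eta\in C_c^\infty(B'_{7/8})$ with $\eta=1$ on $B'_{3/4}$.

\begin{lemma}\label{decay}
There is $\vartheta=\vartheta(d)\in(0,\frac14]$ with the following property. Let $R_j\to0$ and $K_j\to0$ with $K_j^2\ge\kappa(R_j)$. Let $\ell_j\in\mathcal P_{R_j}$ satisfy $H_j=H(\ell_j)\le K_j$ and $|A(\ell_j)|\le K_j^{3/4}$. Then
\begin{equation}\label{cacc}
\int_{Q_1}\eta^2|P\nabla\ell_j|^2d\mu\le CH_j^2+o(K_j^2).
\end{equation}
Along a subsequence there are $\ell_j^*\in\mathcal P_{\vartheta R_j}$ with
\[
H(\ell_j^*)\le\tfrac12\vartheta H_j+o(K_j),\qquad|A(\ell_j^*)|\le(\vartheta K_j)^{3/4}.
\]
\end{lemma}
\begin{proof}
We drop the index $j$, write $\alpha=|A|$ and $\hat\ell=\ell/K$, and assume that $H/K\to\bar H$.

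\emph{Step 1: proof of \eqref{cacc}.} We have $|P\mathbf e|\le|P\nabla\ell|+\alpha$. Hence
\begin{equation}\label{nAn}
|n\cdot An|\le\alpha|P\mathbf e|^2\le2\alpha|P\nabla\ell|^2+2\alpha^3 .
\end{equation}
Set
\[
L=P:\nabla^2\ell+h\cdot\nabla\ell=(h-h_0)\cdot\mathbf e-h\cdot Ax+n\cdot An .
\]
The first variation with respect to $\psi\nabla\ell$ gives
\begin{equation}\label{weak}
\int P\nabla\ell\cdot\nabla\psi\,d\mu_t=-\int\psi L\,d\mu_t .
\end{equation}
By \eqref{scaled} and \eqref{nAn}, $|L|\le2\alpha|P\nabla\ell|^2+E$ with $\int_{Q_1}E\,d\mu=o(K)$. Taking $\psi=\eta^2\ell$ and absorbing the gradient terms gives \eqref{cacc}. It follows that $\int_{Q_1}\eta^2|L|\,d\mu=o(K)$ and $\int_{Q_1}\eta^2|P\mathbf e|^2d\mu\to0$.

\emph{Step 2: the blow-up limit.} Let $\omega_t$ be the image of $\mu_t\lfloor B_1$ under $x\mapsto(x',\hat\ell(x,t))$. Apply \eqref{transport} to functions $\psi(x',\hat\ell)$. The quantity
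\[
\ell_t+v\cdot\nabla\ell=(v-v_0)\cdot\mathbf e-v\cdot Ax
\]
is $o(K)$ in $L^1(\mu)$, while $\int_{Q_1}|v|\,d\mu$ and $|S|(Q_1)$ tend to $0$. So, along a subsequence, $\omega_t$ converges uniformly in $t\in(-1,1)$ to a measure $\omega$ on $B'_{7/8}\times[-1,1]$ which does not depend on $t$. Its first marginal is $\theta\,dx'$.

Let $\Phi(x')$ be the mean of the second variable with respect to $\omega$, given $x'$. Then $|\Phi|\le\bar H$. For $\psi\in C_c^\infty(B'_{3/4})$, the left side of \eqref{weak} also equals $-\int\ell\,(P:\nabla^2\psi+h\cdot\nabla\psi)\,d\mu_t$. Divide by $K$, integrate in time and use Step 1. We get $\int\Phi\,\Delta\psi\,dx'=0$, so $\Phi$ is harmonic in $B'_{3/4}$.

\emph{Step 3: uniform convergence.} We claim that
\begin{equation}\label{unif}
\sup_{Z\cap Q_{1/4}}|\hat\ell-\Phi(x')|\to0 .
\end{equation}
Fix $b\in\R$ and let $\phi=\eta^2(\hat\ell-b)^2$. Then $\phi_t-P:\nabla^2\phi+g\cdot\nabla\phi$ equals
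\begin{multline*}
\frac{2\eta^2(\hat\ell-b)}K\big((h_0-v_0)\cdot\mathbf e-n\cdot An+g\cdot\nabla\ell\big)-2\eta^2|P\nabla\hat\ell|^2\\
-8\eta(\hat\ell-b)\nabla\eta\cdot P\nabla\hat\ell+(\hat\ell-b)^2\big(g\cdot\nabla\eta^2-P:\nabla^2\eta^2\big).
\end{multline*}
By \eqref{nAn} and $|g|\le|\lambda|$, this is at most $C_b(1+|\lambda|/K)$ on $Z\cap Q_1$ for large $j$. By \eqref{scaled}, this bound has integral at most $C_b\sqrt s$ over time intervals of length $s<\frac12$.

Let $q_j\in Z\cap Q_{1/2}$ be any points such that $x'(q_j)\to x_*$, $\hat\ell(q_j)\to z_*$ and $\Theta(q_j)\to\Theta_*$. Apply \eqref{weighted} on the time interval of length $s$ which ends at $q_j$. In the limit,
\begin{equation}\label{key}
\Theta_*(z_*-b)^2\le\int\eta^2(x')\,(z-b)^2\,\Gamma_s(x'-x_*)\,d\omega(x',z)+C_b\sqrt s,
\end{equation}
where $\Gamma_s$ is the heat kernel of $\R^m$.

Suppose first that $\Theta_*=\theta$. Letting $s\to0$ gives $(z_*-b)^2\le1-2b\Phi(x_*)+b^2$ for every $b\in\R$. This forces $z_*=\Phi(x_*)$. By (R1), all but $o(1)$ of the mass of $\mu_0\lfloor B_{1/2}$ lies at points with $\Theta=\theta$. Since $\omega_0\to\omega$, it follows that over $B'_{1/2}$ the measure $\omega$ is carried by the graph of $\Phi$.

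Now let $q_j\in Z\cap Q_{1/4}$ be arbitrary. We have $\Theta_*>0$ by Proposition \ref{clear}. For $b=\Phi(x_*)$ the right side of \eqref{key} tends to $0$ with $s$. Hence $z_*=\Phi(x_*)$, which proves \eqref{unif}.

\emph{Step 4: the new polynomial.} Let $\Phi_2$ be the second order Taylor polynomial of $\Phi$ at $0$. By \eqref{unif}, for $\vartheta\le\frac14$,
\[
\sup_{Z\cap Q_\vartheta}|\ell-K\Phi_2|\le C(d)\vartheta^3H+o(K).
\]
Fix $\vartheta$ with $C(d)\vartheta\le\frac12$. The polynomial $\ell-K\Phi_2$ has linear coefficient $\mathbf e-K\nabla\Phi(0)$, of length $1+O(K^2)$. Its matrix is $A+K\nabla^2\Phi(0)$, of trace $h_0\cdot\mathbf e$.

Normalize the linear coefficient to a unit vector $\mathbf e^*=\mathbf e+O(K)$. Compress the matrix to $(\mathbf e^*)^\perp$, and add a multiple of the projection onto $(\mathbf e^*)^\perp$ so that the trace becomes $h_0\cdot\mathbf e^*$. Replace the coefficient of $t$ by $-\mathbf e^*\cdot v_0$. These changes are $O(K\alpha+K^2)=o(K)$ and give $\tilde\ell\in\mathcal P_R$. Then $\ell^*(x,t)=\vartheta^{-1}\tilde\ell(\vartheta x,\vartheta^2t)$ has the stated flatness. Also $|A(\ell^*)|\le\vartheta(K^{3/4}+CK)\le(\vartheta K)^{3/4}$ for large $j$.
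\end{proof}

\begin{proposition}\label{flat}
There are $R_j\to0$, $K_j\to0$ and $\ell_j\in\mathcal P_{R_j}$ such that
\[
H(\ell_j)=o(K_j),\qquad|A(\ell_j)|\le K_j^{3/4},\qquad\kappa(R_j)\le K_j^2\le C\kappa(\vartheta R_j).
\]
\end{proposition}
\begin{proof}
By a contradiction argument, Lemma \ref{decay} has the following uniform version. For each $\delta>0$, if $R$ and $K$ are small enough and $\ell$ satisfies the hypotheses, there is $\ell^*$ with
\[
H(\ell^*)\le\vartheta\big(\tfrac12H(\ell)+\delta K\big),\qquad|A(\ell^*)|\le(\vartheta K)^{3/4}.
\]
Take $R_0$ small. Let $\ell_0\in\mathcal P_{R_0}$ have $\mathbf e\perp\Pi$, $y_0=0$, and $A$ a multiple of the projection onto $\Pi$. Put
\[
R_j=\vartheta^jR_0,\qquad K_0=\max\{H(\ell_0),\sqrt{\kappa(R_0)}\},\qquad K_{j+1}=\max\{\vartheta K_j,\sqrt{\kappa(R_{j+1})}\}.
\]
Then $K_j\le K_0$ and $K_j\to0$, and $K_0$ is small with $R_0$. Using $\delta\le\frac12$, we define the $\ell_j$ inductively so that they satisfy the hypotheses. As $j\to\infty$ we can let $\delta\to0$. Thus
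\[
\frac{H(\ell_{j+1})}{K_{j+1}}\le\frac12\,\frac{H(\ell_j)}{K_j}+o(1),
\]
and $H(\ell_j)=o(K_j)$.

In case (i), $K_j/R_j$ is bounded, so $K_j^2\le C\kappa(R_{j+1})$. In case (ii), $K_{j+1}^2=\kappa(R_{j+1})$ for infinitely many $j$, since otherwise $\kappa(R_j)=O(R_j^2)$. We keep those $j$ and use $K_j\le K_{j+1}/\vartheta$.
\end{proof}

\section{Brakke's inequality and the motion law}
We work at the scales of Proposition \ref{flat} and drop the index $j$. Let $H=o(K)$ be a positive upper bound for $H(\ell)$, and put $\alpha=|A|\le K^{3/4}$ and $c=v_0\cdot\mathbf e$.

For each $t$ we use normal coordinates $(z,s)$ about the paraboloid $\{\ell(\cdot,t)=0\}$. Here $s$ is the signed distance, which has the sign of $\ell$ and satisfies $|s|\le|\ell|$. The coordinate $z\in\R^m$ is the $x'$-coordinate of the nearest point. Both are functions of $x-ct\mathbf e$. The Euclidean metric and volume element are
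\[
ds^2+\sum_{i,l}g_{il}(z,s)\,dz_idz_l,\qquad dx=G(z)\,\mathcal J(z,s)\,dz\,ds,
\]
where $G=(1+|Az|^2)^{1/2}$, $\mathcal J=\det(I-sB(z))$, and $B$ is the shape operator. We have $\tr B=h_0\cdot\mathbf e+O(\alpha^3)$ in $C^1$, and $h_0=O(K)$. Hence
\begin{equation}\label{jac}
|\mathcal J-1|+|\nabla_z\mathcal J|=o(K^2)\qquad\text{on }Z\cap Q_1 .
\end{equation}
Let $\tau=|P\nabla s|$. On $Z\cap Q_1$ we have $\tau\le|P\nabla\ell|+CH$. So \eqref{cacc} gives
\begin{equation}\label{tilt}
\int_{Q_1}\eta^2\tau^2d\mu=o(K^2).
\end{equation}
Note that $|n\cdot X|\le\tau|X|$ for every vector $X\perp\nabla s$.

\begin{proposition}\label{nogain}
At every regular point, $\delta_p=0$. Consequently $\DD\le0$ outside $\Omega\times J$.
\end{proposition}
\begin{proof}
Choose times $t_-\in(-\frac12,-\frac14)$ and $t_+\in(\frac14,\frac12)$ at which $h$ is the mean curvature and
\[
\int\eta^2(\tau^2+|h-h_0|^2)\,d\mu_{t_\pm}=o(K^2).
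\]
Let $\zeta=\zeta_0(z)/G(z)$. We first show that
\begin{equation}\label{mass}
\mu_{t_\pm}(\zeta)=\theta+o(K^2).
\end{equation}

At time $t=t_\pm$, let $N(z)$ be the sum of the multiplicities of $\mu_t\lfloor B_1$ at the points with coordinate $z$. This function is integer valued. The tangential Jacobian of $x\mapsto z$ is
\[
\frac{|n\cdot\nabla s|}{G\mathcal J}=G^{-1}\big(1+O(\tau^2)+o(K^2)\big).
\]
By the area formula, on $B'_{1/2}$ the image of $G^{-1}\mu_t$ under $z$ differs from $N\,dz$ by a measure of mass $o(K^2)$.

For $Y\in C_c^\infty(B'_{1/2};\R^m)$ put $X=G^{-1}\sum_iY_i(z)\,\partial_{z_i}$. Then
\[
\dv X=G^{-1}(\dv_zY+Y\cdot\nabla_z\log\mathcal J).
\]
The symmetric part of $\nabla X$ is half the Lie derivative of the metric. It contains no $ds$ terms, because the coefficients of $X$ depend only on $z$. Hence $|n\cdot(\nabla X)n|\le C\tau^2(|Y|+|\nabla Y|)$. Since $h$ is normal, $|h\cdot X|\le C|h|\tau|Y|$.

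Insert these facts and \eqref{jac} into $\int\dv X-n\cdot(\nabla X)n+h\cdot X\,d\mu_t=0$. We find that $\nabla N=\dv B'+b'$ in $B'_{1/2}$, for measures $B',b'$ of mass $o(K^2)$. As $N$ is integer valued, Lemma \ref{const} shows that $\int N\zeta_0\,dz$ is within $o(K^2)$ of an integer. This integer is $\theta$ by (R1), and \eqref{mass} follows.

Next we evaluate the other terms of \eqref{transport}. Since $\nabla\zeta\perp\nabla s$ and $v$ is normal, $|v\cdot\nabla\zeta|\le C|v|\tau$. Also $\zeta_t=-c\,\mathbf e\cdot\nabla\zeta$, so the first variation with respect to $\zeta\mathbf e$ gives
\[
\int\zeta_t\,d\mu_t=c\int\zeta\,h\cdot\mathbf e\,d\mu_t+O\Big(K\int\eta^2\tau\,d\mu_t\Big).
\]
By \eqref{transport}, \eqref{scaled}, \eqref{tilt} and \eqref{mass},
\[
\int_{[t_-,t_+)}\zeta\,d\DD=\int_{t_-}^{t_+}\!\!\int\zeta\,h\cdot(v-c\mathbf e)\,d\mu_tdt+o(K^2)=o(K^2).
\]
In the last step we used $|v_0-c\mathbf e|=o(K)$, which holds because $v_0\perp\Pi$ and $\mathbf e^\perp\to\Pi$.

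On the other hand, by (R2) the left side equals $\delta_p\int_{[t_-,t_+)}\zeta\,d\gamma+o(K^2)$. By (R1) and Proposition \ref{flat},
\[
\int_{[t_-,t_+)}\zeta\,d\gamma\ge\tfrac12\theta\,\kappa(\vartheta R)\ge K^2/C .
\]
Hence $\delta_p=0$. Finally $\DD\le\gamma$ by \eqref{Dbound}, so the positive part of $\DD$ is $\delta_p^+\gamma$. It therefore vanishes outside $\Omega\times J$.
\end{proof}

\begin{proposition}\label{law}
For a.e.\ $t$ we have $(h-v)\cdot\nu=\lambda(t)$ a.e.\ on $\partial^*U_t$.
\end{proposition}
\begin{proof}
Let $p$ be a regular point of type (i) such that $x_0\in\partial^*U_{t_0}$, $\Pi=\nu^\perp$, and $t_0$ is a Lebesgue point of $\lambda$. Then $K\le CR$. Replacing $\ell$ by $-\ell$ if necessary, we have $\mathbf e\to\nu$.

In $B'_{1/2}\times(-\frac12,\frac12)\times(-1,1)$, the regions $\{\ell>H\}$ and $\{\ell<-H\}$ are connected and disjoint from $Z$. So $\chi$ is constant on each of them. The blow-up of $U_{t_0}$ is the half space $\{x\cdot\nu>0\}$. Hence, at a fixed small scale $R$ and for small $\ep$, we have $u>\frac12$ on compact subsets of the first region and $u<-\frac12$ on compact subsets of the second. Equation \eqref{req} keeps its form under rescaling.

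Let $V=B_{1/16}(\mathbf e/8)\times(-\frac12,\frac12)$. We claim that
\begin{equation}\label{dist}
\limsup_{\ep\to0}|r^\ep-s|\le2H\qquad\text{at every point }(x_1,t_1)\in V .
\end{equation}
Put $s_1=s(x_1,t_1)$. There is a point with $\ell\le-2H$ at distance $s_1+2H$ from $x_1$, and $r^\ep<0$ there. So the upper bound follows from $|\nabla r^\ep|\le1$.

For the lower bound put $L=s_1-2H$. For small $\varsigma>0$ and small $\ep$, we have $u>\frac12$ on $\overline B_L(x_1)\times[t_1-\varsigma,t_1]$. For $\delta\in(0,1)$ consider on this cylinder the function
\[
\Psi=(1-\delta)\Big(L-\sqrt{|x-x_1|^2+\delta^2}\Big)-\frac{L(t_1-t)}\varsigma-\int_{t_1-\varsigma}^ta\,dt' .
\]
On the parabolic boundary, $\Psi\le0<r^\ep$. At a first contact point we would have $|\nabla r^\ep|\le1-\delta$, and then \eqref{req} would give
\[
\frac\delta\ep-a\le r_t^\ep-\Delta r^\ep\le\Psi_t-\Delta\Psi\le\frac L\varsigma+\frac d\delta-a .
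\]
This is impossible for small $\ep$. Hence $\liminf r^\ep(x_1,t_1)\ge(1-\delta)(L-\delta)-C\sqrt\varsigma$. Letting $\delta,\varsigma\to0$ proves \eqref{dist}.

In $V$ the functions $r^\ep$ are uniformly bounded, and $r_t^\ep-\Delta r^\ep\ge\lambda^\ep-|\beta^\ep|$ by \eqref{req}. Test this inequality with a fixed $0\le\psi\in C_c^\infty(V)$ of integral one, and let $\ep\to0$. By \eqref{dist},
\[
\iint\psi\,(s_t-\Delta s)\,dxdt\ge\iint\psi\lambda\,dxdt-CH .
\]
Now $s_t-\Delta s=(h_0-v_0)\cdot\mathbf e+O(\alpha^2)$, and $\alpha^2+H=o(R)$. Divide by $R$ and let $R\to0$. In the original variables we obtain $(h(p)-v(p))\cdot\nu\ge\lambda(t_0)$. The opposite inequality follows from the symmetry $(u,\lambda^\ep,\nu)\mapsto(-u,-\lambda^\ep,-\nu)$ of \eqref{ac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Propositions \ref{flow} and \ref{law}, $\lambda/\theta=\lambda$ a.e.\ on $\partial^*U_t$, for a.e.\ $t$. Hence $v=h-\lambda\nu$ there, and $\theta=1$ if $\lambda(t)\ne0$. Since $\int_{\partial^*U_t}v\cdot\nu\,d\HH^m=0$, we get $\lambda=\langle h\cdot\nu\rangle$. This proves (c). Parts (a) and (b) follow from Section 3 and Proposition \ref{alltimes}.

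Outside $\Omega\times J$ we have $\DD\le0$. At every time, $\DD(\Omega\times\{t\})=\mu_{t+}(\Omega)-\mu_t(\Omega)\le0$. Also $\int g\cdot v\,d\mu_t=0$, so $\int h\cdot v\,d\mu_t=\int|v|^2d\mu_t$. Now (d) follows from \eqref{transport} with $\zeta=1$.

For (e), let $\EE$ be the set of times at which $\mu_{t+}\le\mu_t$ fails. Recall that $0\notin\EE$. By Proposition \ref{nogain}, $\DD\le0$ outside $\Omega\times\EE$, which gives \eqref{brakke}.

Let $t\in\EE$. By Proposition \ref{alltimes}, the multiplicity of $\mu_{t+}$ exceeds that of $\mu_t$ by at least $1$ on a set of positive measure. The multiplicity of $\mu_t$ is at most $CD(t)$ by \eqref{dens}. So Proposition \ref{defect} and \eqref{Lam} give
\begin{equation}\label{cost}
C_2\big(\mu_t(\Omega)-\mu_{t+}(\Omega)\big)\ge\Lambda_0(\{t\})\ge\log\Big(1+\frac1{CD(t)}\Big).
\end{equation}
The jumps of the mass add up to at most $\Per(U_0)$, and the finiteness statements follow.
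\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take a flow given by Theorem \ref{main1}. Let $T_1$ be the infimum of the times $t$ such that $t\in\EE$ or $\mu_t(\Omega)>\Per(U_t)+\delta$. The set $\EE$ is finite, the perimeter is lower semicontinuous, and $\mu_t(\Omega)\le\Per(U_0)$. Hence $T_1>0$. If $T_1=\infty$ we are done.

Otherwise we keep this flow on $[0,T_1]$, and continue it for $t>T_1$ by a flow which starts from the set $U_{T_1}$. This set satisfies a bound of the form \eqref{dens0}, because $\|\nabla\chi_{U_{T_1}}\|\le\mu_{T_1}$. Repeating the construction gives times $0=T_0<T_1<T_2<\cdots$.

At each restart the measure can only decrease, and all pieces have the same constant $C_2$. So the concatenated flow satisfies \eqref{gauss}. It therefore satisfies \eqref{dens}, with a constant $D$ independent of the number of restarts.

Suppose that $T_{l+1}$ is an exceptional time of the piece starting at $T_l$. Then \eqref{cost}, together with $\|\nabla\chi_{U_t}\|\le\mu_{t+}$ for that piece, gives $\Per(U_{T_{l+1}})\le\Per(U_{T_l})-c$, where $c>0$ is independent of $l$. In the other case, lower semicontinuity gives $\Per(U_{T_{l+1}})\le\Per(U_{T_l})-\delta$. So the construction stops after finitely many steps, and the last piece is defined for all later times.

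The defect measure of the concatenated flow is nonpositive between the restarts. At $T_l$ it equals $\|\nabla\chi_{U_{T_l}}\|-\mu_{T_l}\le0$. Hence \eqref{brakke} holds for all $t_1<t_2$. Properties (b), (c) and (d) pass from the pieces to the whole flow, and $\mu_t(\Omega)\le\Per(U_t)+\delta$ unless $t$ is one of the $T_l$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{Al86} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986), 1--28.
\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis, \emph{Front propagation and phase field theory}, SIAM J. Control Optim. 31 (1993), 439--469.
\bibitem{Br} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.
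\bibitem{BB} M. Brassel and E. Bretin, \emph{A modified phase field approximation for mean curvature flow with conservation of the volume}, Math. Methods Appl. Sci. 34 (2011), 1157--1180.
\bibitem{BS} L. Bronsard and B. Stoth, \emph{Volume-preserving mean curvature flow as a limit of a nonlocal Ginzburg--Landau equation}, SIAM J. Math. Anal. 28 (1997), 769--807.
\bibitem{CHL} X. Chen, D. Hilhorst and E. Logak, \emph{Mass conserving Allen--Cahn equation and volume preserving mean curvature flow}, Interfaces Free Bound. 12 (2010), 527--549.
\bibitem{CT} A. Chiesa and K. Takasao, \emph{Brakke inequality and the existence of Brakke-flow for volume preserving mean curvature flow}, arXiv:2505.23222.
\bibitem{DP} A. De Rosa and A. Pigati, \emph{Anisotropic min-max via phase transitions}, preprint, 2025.
\bibitem{Ec} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
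\bibitem{ES} J. Escher and G. Simonett, \emph{The volume preserving mean curvature flow near spheres}, Proc. Amer. Math. Soc. 126 (1998), 2789--2796.
\bibitem{Ga} M. Gage, \emph{On an area-preserving evolution equation for plane curves}, Contemp. Math. 51 (1986), 51--62.
\bibitem{Go} D. Golovaty, \emph{The volume-preserving motion by mean curvature as an asymptotic limit of reaction-diffusion equations}, Quart. Appl. Math. 55 (1997), 243--298.
\bibitem{Hu} G. Huisken, \emph{The volume preserving mean curvature flow}, J. Reine Angew. Math. 382 (1987), 35--48.
\bibitem{Il} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993), 417--461.
\bibitem{It} T. Itoh, \emph{The Besicovitch covering theorem for parabolic balls in Euclidean space}, Hiroshima Math. J. 48 (2018), 279--289.
\bibitem{KL} M. Kroemer and T. Laux, \emph{Quantitative convergence of the nonlocal Allen--Cahn equation to volume-preserving mean curvature flow}, arXiv:2309.12409.
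\bibitem{LS} T. Laux and T. M. Simon, \emph{Convergence of the Allen--Cahn equation to multiphase mean curvature flow}, Comm. Pure Appl. Math. 71 (2018), 1597--1647.
\bibitem{LW} Y. T. Liu and M. Workman, \emph{Parabolic rectifiability of the Brakke flow}, arXiv:2606.22441.
\bibitem{Me} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013), 709--763.
\bibitem{MR} L. Mugnai and M. R\"oger, \emph{The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound. 10 (2008), 45--78.
\bibitem{MSS} L. Mugnai, C. Seis and E. Spadaro, \emph{Global solutions to the volume-preserving mean-curvature flow}, Calc. Var. Partial Differential Equations 55 (2016), Art. 18.
\bibitem{Po} A. Poiatti, \emph{Varifold solutions to volume-preserving mean curvature flow: existence and weak-strong uniqueness}, preprint, 2025.
\bibitem{Pr} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.
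\bibitem{RT} M. R\"oger and Y. Tonegawa, \emph{Convergence of phase-field approximations to the Gibbs--Thomson law}, Calc. Var. Partial Differential Equations 32 (2008), 111--136.
\bibitem{RS} J. Rubinstein and P. Sternberg, \emph{Nonlocal reaction-diffusion equations and nucleation}, IMA J. Appl. Math. 48 (1992), 249--264.
\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Ta17} K. Takasao, \emph{Existence of weak solution for volume preserving mean curvature flow via phase field method}, Indiana Univ. Math. J. 66 (2017), 2015--2035; arXiv:1511.01687.
\bibitem{Ta23} K. Takasao, \emph{The existence of a weak solution to volume preserving mean curvature flow in higher dimensions}, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2201.10850.
\bibitem{To} Y. Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. 33 (2003), 323--341.
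\end{thebibliography}
\end{document}
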